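# On the zero-cycles supported on coisotropic subvarieties of a hyper-Kähler manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective hyper-Kähler manifold of arbitrary deformation type, with $b_2\ge5$, whose Néron–Severi lattice has infinitely many isometries. We show that a single codimension $i$ subvariety foliated by $i$-dimensional constant cycle subvarieties contains a representative of the class of every constant cycle subvariety of dimension at least $i$, provided that both satisfy a numerical condition called mobility. The condition holds for the exceptional loci of all birational contractions. Thus exceptional loci of equal codimension support the same zero-cycles, and all Lagrangian projective spaces in $X$ define the same zero-cycle. When $X$ has a Lagrangian fibration, these subvarieties support the expected part of the Beauville decomposition of $\mathrm{CH}_0(X)$.

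## 1. Introduction

Beauville [3] conjectured that the Bloch–Beilinson filtration of a projective hyper-Kähler manifold has a natural splitting. For zero-cycles, Voisin [20] proposed to construct this splitting from the orbits of points under rational equivalence.

Let $\dim X=2n$. A subvariety is *constant cycle* if all its points have the same class in $\mathrm{CH}_0(X)$ [7]. Let $S_iX$ be the set of points whose orbit has dimension at least $i$, and let $S_i\mathrm{CH}_0(X)$ be the subspace they generate. Following [11], a *$C^i$-subvariety* is a subvariety of codimension $i$ contained in $S_iX$. It is coisotropic, and its *leaves* are constant cycle subvarieties of dimension $i$ [20, Theorem 1.3].

**Conjecture 1.1** (Voisin). *There are $C^i$-subvarieties for all $0\le i\le n$, and $S_\bullet\mathrm{CH}_0(X)$ is opposite to the Bloch–Beilinson filtration.*

The conjecture was established by Voisin for Hilbert schemes of K3 surfaces [19, 20] and by Lin for generalized Kummer varieties [11]. See [17, 18] for moduli spaces of sheaves on K3 surfaces.

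Once $C^i$-subvarieties have been constructed, the main difficulty is a comparison problem: one must show that every other large orbit meets them. In [19] and [11] this is done by induction on the number of points on a surface. For $i=1$ one can use the positivity of divisors, as Charles, Mongardi and Pacienza do for uniruled divisors [4]. In higher codimension there is no such positivity. For instance, a Lagrangian projective space is contractible.

We study this comparison problem with no assumption on the deformation type. Let $q$ be the Beauville–Bogomolov form and $N=\mathrm{NS}(X)$. We assume throughout that
$$b_2(X)\ge5\quad\text{and}\quad O(N,q)\text{ is infinite.}\tag{H}$$
Hypothesis (H) holds whenever the Picard number $\rho$ is at least $3$. For $\rho=2$, the group $O(N,q)$ is infinite exactly when $N$ contains no nonzero isotropic vector.

**Definition 1.2.** A subvariety $Z\subset X$ of dimension $d$ is *mobile* if $\int_Ze^d\neq0$ for some $e\in N_{\mathbf R}$ with $q(e)=0$. A $C^i$-subvariety *has mobile leaves* if its general leaf is mobile.

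**Theorem 1.3.** *Let $V$ be a $C^i$-subvariety with mobile leaves, where $1\le i\le n$. Let $Z$ be a constant cycle subvariety such that either*

*i) $Z$ is mobile and $\dim Z\ge i$, or*

*ii) $\dim Z\ge2i-1$.*

*Then the points of $Z$ are rationally equivalent in $X$ to a point of $V$.*

The conclusion concerns single points, not merely linear combinations of points. Write $\mathrm{cl}(V)\subset\mathrm{CH}_0(X)$ for the set of classes of points of $V$.

**Corollary 1.4.** *Let $V$ and $V'$ be irreducible components of the exceptional loci of two birational contractions of $X$. If $\operatorname{codim}V'\ge\operatorname{codim}V$, then $\mathrm{cl}(V')\subset\mathrm{cl}(V)$. In particular, $\mathrm{cl}(V)$ depends only on the codimension of $V$.*

*Moreover, all mobile Lagrangian constant cycle subvarieties of $X$ define the same zero-cycle. This applies to all Lagrangian projective spaces.*

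Let $S_i^{\rm mob}\mathrm{CH}_0(X)\subset S_i\mathrm{CH}_0(X)$ be generated by the points of the mobile constant cycle subvarieties of dimension at least $i$.

**Corollary 1.5.** *If $V$ is a $C^i$-subvariety with mobile leaves, then*
$$S_{2i-1}\mathrm{CH}_0(X)\subset S_i^{\rm mob}\mathrm{CH}_0(X)=\operatorname{Im}\big(\mathrm{CH}_0(V)\to\mathrm{CH}_0(X)\big).$$
*The latter group is supported on a single subvariety of dimension $2n-2i$.*

The dimension $2n-2i$ is the one predicted by Conjecture 1.1.

If $X$ has a Lagrangian fibration, the Beauville decompositions of the smooth fibres induce a decomposition $\mathrm{CH}_0(X)=\bigoplus_{k=0}^n\mathrm{CH}_0(X)_{2k}$, recalled in Section 5. One of the two inclusions in the main theorem of [11] then has the following analogue.

**Theorem 1.6.** *Suppose that $X$ has a Lagrangian fibration, and let $V$ be a $C^i$-subvariety with mobile leaves. Then $\operatorname{Im}(\mathrm{CH}_0(V)\to\mathrm{CH}_0(X))$ is a graded subspace of $\mathrm{CH}_0(X)$, and it contains $\bigoplus_{k\le n-i}\mathrm{CH}_0(X)_{2k}$.*

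These results fall short of Conjecture 1.1. We do not construct $C^i$-subvarieties on an arbitrary $X$, and we have not removed the mobility assumption in the range $i\le\dim Z<2i-1$.

The idea of the proof is to replace positivity by dynamics. A hyperbolic monodromy operator is induced by a limit of graphs of isomorphisms, as in the work of Huybrechts [6] and Rieß [15]. This correspondence permutes the orbits of points. Its iterates push the class of $V$ towards a power of an isotropic class, by an argument related to Oguiso's computation of dynamical degrees [14]. High iterates of $V$ therefore meet $Z$. They also meet $V$ itself along a subvariety dominating the space of leaves, which shows that iteration has not changed $\mathrm{cl}(V)$.

Section 2 collects the properties of $C^i$-subvarieties and of mobility. Section 3 constructs the correspondences and studies their iterates. Theorem 1.3 and its corollaries are proved in Section 4, and Theorem 1.6 in Section 5.

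### 1.1. Conventions and notations

We work over $\mathbf C$. Subvarieties are closed and irreducible, and Chow groups have rational coefficients. A birational contraction is a birational morphism onto a normal projective variety. We denote by $\sigma$ a symplectic form on $X$.

## 2. $C^i$-subvarieties and mobility

### 2.1. The space of leaves

Let $V$ be a $C^i$-subvariety. By [20, Lemma 1.1 and Theorem 1.3], there are a resolution $f:\widetilde V\to V\subset X$ and a surjective morphism $p:\widetilde V\to W$ to a smooth projective variety of dimension $2n-2i$, with the following properties. The general fibre of $p$ is connected and maps birationally onto a constant cycle subvariety $F$, the general leaf. Moreover,
$$f^*\sigma=p^*\sigma_W$$
for a generically nondegenerate holomorphic two-form $\sigma_W$. Hence, for all $e\in H^2(X,\mathbf R)$,
$$\int_Ve^i(\sigma\bar\sigma)^{n-i}=\int_Fe^i\cdot\int_W(\sigma_W\bar\sigma_W)^{n-i},\tag{2.1}$$
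and the last factor is nonzero.

**Lemma 2.1.** *If $\Sigma\subset V$ is a subvariety on whose smooth locus $\sigma^{n-i}$ is not identically zero, then $\mathrm{cl}(\Sigma)=\mathrm{cl}(V)$.*

*Proof.* A multisection of $p$, divided by its degree, defines a homomorphism $\Theta:\mathrm{CH}_0(W)\to\mathrm{CH}_0(X)$. The maps $f_*$ and $\Theta\circ p_*$ agree on the points of a dense open subset of $\widetilde V$. These points generate $\mathrm{CH}_0(\widetilde V)$. Thus, for every $v\in\widetilde V$, the class of $f(v)$ depends only on $p(v)$.

Choose a component $\widetilde\Sigma$ of $f^{-1}(\Sigma)$ dominating $\Sigma$. The form $p^*\sigma_W^{n-i}=f^*\sigma^{n-i}$ is nonzero on its smooth locus. Since $\dim W=2n-2i$, we have $p(\widetilde\Sigma)=W$. $\square$

### 2.2. Mobile subvarieties

For a subvariety $Z$ of dimension $d$, put $P_Z(\alpha)=\int_Z\alpha^d$. This is a nonzero homogeneous polynomial on $N_{\mathbf R}$ with rational coefficients.

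Let $\partial$ be the set of real isotropic lines in $N_{\mathbf R}$. If $\rho\ge3$, it is a connected real analytic manifold, Zariski dense in the irreducible quadric $q=0$. If $\rho=2$, it consists of two Galois conjugate points, by (H). In both cases,
$$Z\text{ is mobile}\iff q\nmid P_Z\iff P_Z\neq0\text{ on a dense open subset of }\partial.\tag{2.2}$$

**Lemma 2.2.**

*i) If a nonzero class $\beta\in N$ restricts to zero in $H^2(Z,\mathbf Q)$, then $Z$ is mobile.*

*ii) Let $i\ge1$. If $Z$ is mobile of dimension at least $i$, or if $\dim Z\ge2i-1$, then $Z$ contains a mobile subvariety of dimension $i$.*

*Proof.* i) We have $\partial_\beta P_Z=0$. In suitable linear coordinates $P_Z$ therefore omits one variable, and so does each of its factors. Since $q$ is nondegenerate, it is not a factor.

ii) Suppose that $d=\dim Z\ge2$, and write $P_Z=q^rQ$ with $q\nmid Q$. A general hyperplane section $Z'$ in a very ample class $h$ is irreducible, and $P_{Z'}=\frac1d\partial_hP_Z$.

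If $r\ge1$, then
$$\partial_hP_Z=q^{r-1}\big(rQ\,\partial_hq+q\,\partial_hQ\big)$$
is divisible by exactly $q^{r-1}$.

If $r=0$, choose an isotropic $e$ with $P_Z(e)\ne0$. By Euler's formula, the differential of $P_Z$ at $e$ is nonzero. As very ample classes span $N_{\mathbf R}$, we can choose $h$ with $P_{Z'}(e)\ne0$.

Successive hyperplane sections now prove the assertion when $Z$ is mobile. In the other case we may assume that $d=2i-1$. Then $r\le i-1$, so $i-1$ hyperplane sections suffice. $\square$

## 3. Monodromy correspondences

### 3.1. Construction

Let $G$ be the group of monodromy operators of $H^2(X,\mathbf Z)$ that act as the identity on $N^\perp$. Its elements are Hodge isometries.

The monodromy group has finite index in $O(H^2(X,\mathbf Z))$ when $b_2\ge5$; see [1]. An isometry of $N$ acting trivially on $N^\vee/N$ extends by the identity on $N^\perp$. Therefore $G$ has finite index in $O(N)$.

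**Proposition 3.1.** *For every $\gamma\in G$ there is an effective cycle $\Gamma$ of dimension $2n$ on $X\times X$ with the following properties.*

*i) The action $\Phi$ of $\Gamma$ on $H^*(X,\mathbf Q)$ is a ring automorphism preserving $\int_X$. It equals $\gamma$ on $H^2$, and its inverse is the action of the transpose of $\Gamma$.*

*ii) If $(x,y)\in|\Gamma|$, then $[y]=\Gamma_*[x]$ and $[x]=\Gamma^*[y]$ in $\mathrm{CH}_0(X)$. In particular, $\Gamma_*$ and $\Gamma^*$ are mutually inverse on $\mathrm{CH}_0(X)$.*

*Proof.* Two markings of $X$ differing by $\gamma$ give points in the same component of the marked moduli space, and they have the same period. By the global Torelli theorem they are inseparable [13, Theorem 2.2].

Identify the bases of their Kuranishi families by the period map. The fibres are then isomorphic as marked manifolds over an open set whose closure contains the origin. As in the proof of [6, Theorem 4.3], a sequence of graphs of these isomorphisms converges to an effective cycle $\Gamma$ on $X\times X$; see also [13, Theorem 3.2]. This proves i).

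In the relative cycle space, the graphs of isomorphisms form a Zariski open subset. Choose a disc through $\Gamma$ whose other points are such graphs. We obtain two smooth families $\mathcal X$ and $\mathcal X'$ over the disc, each with central fibre $X$, and a bimeromorphic map between them. Its graph $\mathcal G$ has central fibre supported on $|\Gamma|$.

The projection $\mathcal G\to\mathcal X$ is a proper modification of a manifold. By Hironaka's theorem it is dominated, locally on $\mathcal X$, by a sequence of blow-ups with smooth centres. Its fibres are therefore rationally chain connected. Hence all points of
$$\Gamma(x)=\{y\mid(x,y)\in|\Gamma|\}$$
are rationally equivalent in $X$. The class $\Gamma_*[x]$ has degree one and is supported on $\Gamma(x)$, so it is the class of each of these points. The other projection is treated in the same way. $\square$

### 3.2. Iteration

Let $e_+,e_-\in N_{\mathbf R}$ be isotropic classes with $q(e_+,e_-)\neq0$. Let $Y\in\mathfrak{so}(H^2(X,\mathbf R),q)$ act by $\pm1$ on $e_\pm$ and by zero on their orthogonal complement.

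We use the following results of Looijenga–Lunts and Verbitsky; see [12] and [5, §2].

- The algebra $\mathfrak{so}(H^2,q)$ is the semisimple part of the degree zero piece of the Lie algebra generated by the Lefschetz operators and their duals. It acts on $H^*(X)$ by derivations.
- The operator acting on $H^{p,q}$ by $(p-q)/2$ belongs to its complexification.

Over $\mathbf C$, this last operator is conjugate to $Y$. Since $h^{2i,0}=1$ for $i\le n$, it follows that $Y$ is diagonalizable on $H^{2i}$, with integral eigenvalues at most $i$, and that the eigenvalue $i$ is simple. Its eigenspace is spanned by $e_+^i$. By duality, $-i$ is a simple eigenvalue on $H^{4n-2i}$.

**Lemma 3.2.** *The classes $e_-^i(\sigma\bar\sigma)^{n-i}$ and $e_-^ne_+^{n-i}$ are proportional, and both pair nontrivially with $e_+^i$.*

*Proof.* Both lie in the eigenspace of $Y$ for $-i$ in $H^{4n-2i}$. The two pairings are nonzero by Fujiki's formula $\int_X\alpha^{2n}=c\,q(\alpha)^n$, applied to $\alpha=ae_++be_-+s\sigma+t\bar\sigma$. $\square$

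We call $\gamma\in G$ *hyperbolic* if $\gamma e_\pm=\lambda^{\pm1}e_\pm$ for some $\lambda>1$ and some nonzero classes $e_\pm$ on the boundary of the positive cone of $N_{\mathbf R}$.

**Proposition 3.3.** *Let $\gamma$ be hyperbolic and let $\Phi$ be as in Proposition 3.1. For $i\le n$ and $a\in H^{2i}(X,\mathbf R)$,*
$$\lim_{m\to\infty}\lambda^{-im}\Phi^m(a)=\frac{\int_Xa\,e_-^i(\sigma\bar\sigma)^{n-i}}{\int_Xe_+^ie_-^i(\sigma\bar\sigma)^{n-i}}\;e_+^i.$$

*Proof.* Since $\Phi$ is a graded ring automorphism, it normalizes $\mathfrak{so}(H^2,q)$ and acts on it through conjugation by $\gamma$. So it commutes with $Y$.

The ring automorphism $U=\lambda^{-Y}\Phi$ is real, preserves the Hodge decomposition and $\int_X$, and fixes $\omega=e_++e_-$. The class $\omega$ satisfies hard Lefschetz and the Hodge–Riemann relations. Indeed, the connected group with Lie algebra $\mathfrak{so}(H^{1,1}(X,\mathbf R))$ acts by ring automorphisms preserving the Hodge decomposition, and it moves $\omega$ to a Kähler class. Thus $U$ preserves a positive definite Hermitian form, and its powers are bounded.

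Now $\Phi^m=\lambda^{mY}U^m$ and $Ue_+^i=e_+^i$. The limit is therefore the component of $a$ in the eigenspace of $Y$ for $i$. By Lemma 3.2, its coefficient is found by pairing with $e_-^i(\sigma\bar\sigma)^{n-i}$. $\square$

**Lemma 3.4.** *Given finitely many mobile subvarieties $Z_j$, there is a hyperbolic $\gamma\in G$ such that $P_{Z_j}(e_+)\neq0$ and $P_{Z_j}(e_-)\neq0$ for all $j$.*

*Proof.* If $\rho=2$, the square of any element of infinite order works, by (2.2).

If $\rho\ge3$, then $G$ is a lattice in the isometry group of the hyperbolic space with boundary $\partial$. Its limit set is all of $\partial$. The pairs of fixed points of its hyperbolic elements are thus dense in $\partial\times\partial$, and we conclude by (2.2). $\square$

## 4. The support of the mobile orbits

*Proof of Theorem 1.3.* By Lemma 2.2, we may assume that $Z$ is mobile of dimension exactly $i$. Apply Lemma 3.4 to $Z$ and to the general leaf $F$ of $V$, and let $\Gamma$ be the corresponding cycle.

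Apply Proposition 3.3 to $\Gamma$ and to its transpose. By (2.1), there are nonzero constants $c_+$ and $c_-$ such that
$$\lambda^{-im}\Phi^{\pm m}[V]\longrightarrow c_\pm e_\pm^i.\tag{4.1}$$

Let $V_m\subset X$ be the closed subset obtained from $V$ by applying the set-theoretic correspondence $|\Gamma|$ a total of $m$ times. Define $V_{-m}$ in the same way using the transpose. By refined intersection theory, $\Phi^{\pm m}[V]$ is the class of a codimension $i$ cycle supported on $V_{\pm m}$. By Proposition 3.1,
$$\mathrm{cl}(V_{\pm m})=\Gamma_*^{\pm m}\,\mathrm{cl}(V).\tag{4.2}$$

Since $P_Z(e_+)\ne0$, formula (4.1) gives $\Phi^m[V]\cdot[Z]\ne0$ for large $m$. Hence $V_m$ meets $Z$, and
$$\mathrm{cl}(Z)\subset\Gamma_*^m\,\mathrm{cl}(V).\tag{4.3}$$

Since $P_F(e_-)\neq0$, formulas (4.1) and (2.1) also give
$$\int_X\Phi^{-m}[V]\cdot[V]\cdot(\sigma\bar\sigma)^{n-i}\neq0$$
for large $m$. The product $\Phi^{-m}[V]\cdot[V]$ is represented by a cycle of dimension $2n-2i$ supported on $V_{-m}\cap V$. The form $\sigma^{n-i}$ must be nonzero on some component $\Sigma$ of this cycle. By Lemma 2.1 and (4.2),
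$$\mathrm{cl}(V)=\mathrm{cl}(\Sigma)\subset\mathrm{cl}(V_{-m})=\Gamma_*^{-m}\,\mathrm{cl}(V).$$
Therefore
$$\Gamma_*^m\,\mathrm{cl}(V)\subset\mathrm{cl}(V)\quad\text{for all large }m.\tag{4.4}$$
Together with (4.3), this proves the theorem. $\square$

**Lemma 4.1.** *Let $V$ be a $C^i$-subvariety and $V'$ a $C^j$-subvariety, both with mobile leaves. If $j\ge i$, then $\mathrm{cl}(V')\subset\mathrm{cl}(V)$.*

*Proof.* The points of $V'$ that are rationally equivalent to a point of $V$ form a countable union of closed subsets. By Theorem 1.3, this union contains a dense open subset of $V'$. One of the closed subsets is therefore $V'$. $\square$

*Proof of Corollary 1.4.* Let $\nu:X\to\bar X$ be a birational contraction, and let $V$ be a component of codimension $i$ of its exceptional locus. Then $V$ is coisotropic, and the general fibres of $\nu|_V$ have dimension $i$; see [21] and [2, §4]. The fibres of $\nu$ are rationally chain connected, by the theorem of Hacon and McKernan [8].

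Thus $V$ is a $C^i$-subvariety whose leaves are contracted by $\nu$. The pullback of an ample class on $\bar X$ vanishes on these leaves, so they are mobile by Lemma 2.2. The first assertion now follows from Lemma 4.1.

The second assertion is the case $i=j=n$ of Lemma 4.1. A projective space in $X$ is mobile by Lemma 2.2, because $\rho\ge2$. $\square$

*Proof of Corollary 1.5.* By Theorem 1.3, both $S_{2i-1}\mathrm{CH}_0(X)$ and $S_i^{\rm mob}\mathrm{CH}_0(X)$ lie in the image of $\mathrm{CH}_0(V)$. Conversely, this image equals the image of $\mathrm{CH}_0(\widetilde V)$, so it is generated by points on general leaves.

Finally, the image in $V$ of a general complete intersection of dimension $2n-2i$ in $\widetilde V$ satisfies the hypothesis of Lemma 2.1. $\square$

## 5. Comparison with the Beauville decomposition

Let $\pi:X\to B$ be a Lagrangian fibration, and let $\ell\in N$ be the pullback of an ample class on $B$. The class $\ell$ is isotropic.

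### 5.1. The induced decomposition

The generic fibre of $\pi$ is a torsor of finite order $d$ under an abelian variety. Multiplication by $r=d+1$ therefore defines a rational self-map $\varphi$ of $X$ over $B$. On a general fibre $A$, we take a fixed point of $\varphi$ as the origin, so that $\varphi|_A=[r]$.

In Beauville's decomposition $\mathrm{CH}_0(A)=\bigoplus_{k=0}^n\mathrm{CH}_0(A)_k$, the map $[r]_*$ acts on the $k$-th summand by $r^k$. The points of the fibres over any dense open subset of $B$ generate $\mathrm{CH}_0(X)$. Hence
$$\mathrm{CH}_0(X)=\bigoplus_{k=0}^n\mathrm{CH}_0(X)_{2k},\qquad\mathrm{CH}_0(X)_{2k}:=\ker(\varphi_*-r^k),$$
and $\mathrm{CH}_0(X)_{2k}$ is generated by the images of the groups $\mathrm{CH}_0(A)_k$ of those fibres.

### 5.2. Proof of Theorem 1.6

Let $C$ be the image of $\mathrm{CH}_0(V)$ in $\mathrm{CH}_0(X)$.

*Step 1: we may assume that $V$ dominates $B$ and that its leaves are generically finite over their images in $B$.*

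Choose $\gamma$ by applying Lemma 3.4 to the general leaf of $V$, so that (4.1), (4.2) and (4.4) hold. The eigenvector $e_+$ is not proportional to a rational class, so $q(e_+,\ell)\ne0$. By (4.1) and Lemma 3.2,
$$\int_X\Phi^m[V]\cdot\ell^i(\sigma\bar\sigma)^{n-i}\neq0$$
for large $m$. There is thus a subvariety $V'\subset V_m$, of codimension $i$ in $X$, such that
$$\int_{V'}\ell^i(\sigma\bar\sigma)^{n-i}\neq0.\tag{5.1}$$

By (4.2) and (4.4) we have $\mathrm{cl}(V')\subset\mathrm{cl}(V)$, so $V'$ is a $C^i$-subvariety. By (2.1) and (5.1), its general leaf $F'$ satisfies $\int_{F'}\ell^i\ne0$. So $F'$ is mobile and $\dim\pi(F')=i$.

By Lemma 3.2, the class $\ell^i(\sigma\bar\sigma)^{n-i}$ is divisible by $\ell^n$. Hence (5.1) also shows that $V'$ dominates $B$. Lemma 4.1 gives $\mathrm{cl}(V')=\mathrm{cl}(V)$, and we replace $V$ by $V'$.

*Step 2: $C$ is graded.*

For a general leaf $F$, the closure of $\varphi(F)$ is a constant cycle subvariety of dimension $i$. Its image in $B$ is $\pi(F)$, which has dimension $i$, so it is mobile. By Theorem 1.3, $\varphi_*[v]\in C$ for general $v\in V$. These points generate $C$. Thus $C$ is stable under $\varphi_*$, and is therefore graded.

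*Step 3: $C$ contains $\mathrm{CH}_0(X)_{2k}$ for $k\le n-i$.*

Let $A$ be a general fibre, and let $\theta$ be the restriction to $A$ of an ample class. The image of $H^{2i}(X,\mathbf Q)\to H^{2i}(A,\mathbf Q)$ is spanned by $\theta^i$ [16]. The nonzero effective cycle $V_A=V\cap A$ is thus homologous to a positive multiple of $\theta^i$.

Let $\mathfrak h(A)=\bigoplus_j\mathfrak h^j(A)$ be the canonical decomposition of the Chow motive of $A$. The group of zero-cycles of $\mathfrak h^{2n-k}(A)$ is $\mathrm{CH}_0(A)_k$. Intersection with $V_A$, followed by projection, defines a morphism
$$u:\mathfrak h^{2n-k-2i}(A)(-i)\longrightarrow\mathfrak h^{2n-k}(A).$$

Since $k\le n-i$, Künnemann's motivic hard Lefschetz theorem [10] provides a morphism $s$ in the opposite direction such that $u\circ s-\mathrm{id}$ is homologically trivial. This difference is nilpotent by Kimura's theorem [9]. So $u\circ s$ is invertible, and $u$ is split surjective.

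Consequently, every element of $\mathrm{CH}_0(A)_k$ is the $k$-th component of a zero-cycle supported on $V_A$. Since $C$ is graded, it contains the image of $\mathrm{CH}_0(A)_k$. Letting $A$ vary completes the proof. $\square$

### 5.3. Final remarks

i) For $i=n$, Theorem 1.6 shows that the class of any mobile Lagrangian constant cycle subvariety spans $\mathrm{CH}_0(X)_0$, for every Lagrangian fibration of $X$.

ii) If $Z$ is not mobile, then $\int_Ze_+^{\dim Z}=0$ for every hyperbolic $\gamma$, and the leading term in (4.1) gives no information. Treating such subvarieties in the range $i\le\dim Z<2i-1$, or treating Picard number one, requires a further idea.
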